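\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\GT}{\mathrm{GT}}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\ad}{ad}

\title{Galois symmetries of little disks at the primes $2$, $3$ and $5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Vaintrob showed that the log motivic Galois group, and with it the absolute Galois group of $\qq$, acts on chains on the little disks operad. We determine the image and the kernel of the Galois action at the primes $\ell=2,3,5$. Every homotopy automorphism of the $\ell$-complete little disks operad comes from the Galois group. The group of their homotopy classes is $\Gal(\Omega_\ell/\qq)$, where $\Omega_\ell$ is the maximal pro-$\ell$ extension of $\qq(\mu_\ell)$ unramified outside $\ell$ and $\infty$. Equivalently, the pro-$\ell$ Grothendieck--Teichm\"uller group equals this Galois group. The proof combines the recently established Deligne--Drinfeld bound with a freeness theorem for derivations in characteristic $\ell$. We also prove surjectivity up to any fixed weight for all but finitely many primes.
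\end{abstract}

\tableofcontents

\section{Introduction}

The spaces of the little disks operad $LD$ are homotopy equivalent to the configuration spaces $\mathrm{Conf}_n$ of points on the affine line, which are varieties over $\qq$. The composition maps are not algebraic, but Vaintrob \cite{V} modelled them using logarithmic schemes. His main theorem on $LD$ says that for a commutative ring $\Lambda$, the $\Lambda$-points of a \emph{log motivic Galois group} act on the operad $C_*(LD,\Lambda)$. In particular $\Gamma_\qq=\Gal(\bar\qq/\qq)$ acts on $\ell$-adic chains. Assuming a conjecture of Vologodsky, he deduced an action of the mixed Tate Galois group on rational chains, as predicted by Kontsevich \cite{K}. Further logarithmic models have since been given in \cite{DPP,BHK}, and motives of log schemes have been constructed in \cite{Shu,P}.

Given such an action, one wants to know its kernel, and whether the operad has any other symmetries. We answer both questions at the first three primes, without inverting the prime.

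\subsection{Rational coefficients and the Deligne--Drinfeld conjecture}
Over $\qq$ the answer is now known. By Fresse \cite{F}, the homotopy classes of automorphisms of the rationalized operad form Drinfeld's group $\GT(\qq)$ \cite{Dr}. By Brown \cite{B}, the Galois group of mixed Tate motives over $\zz$ embeds in $\GT$. The Deligne--Drinfeld conjecture, proved in 2026 by OpenAI \cite{O} and in simplified form by Willwacher \cite{W}, shows that this embedding is an isomorphism.

\subsection{Integral coefficients and questions of Ihara}
Horel \cite{H} proved the profinite analogue of Fresse's theorem. At a single prime the relevant group is the pro-$\ell$ Grothendieck--Teichm\"uller group $\GT_\ell$, and the Galois action is a homomorphism
$$\rho_\ell:\Gamma_\qq\to\GT_\ell .$$
Its surjectivity is the pro-$\ell$ form of the question whether $\Gamma_\qq=\widehat{\GT}$. The rational theory only shows that the image has finite index in each graded piece of the weight filtration. Ihara \cite{I02} raised the problem of comparing the corresponding lattices.

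Let $\Omega_\ell$ be the maximal pro-$\ell$ extension of $\qq(\mu_\ell)$ unramified outside $\ell$ and $\infty$. The group $\Gal(\Omega_\ell/\qq)$ is the mixed Tate quotient of $\Gamma_\qq$ at $\ell$: it is cut out by the iterated extensions of the modules $\ff_\ell(n)$ which are unramified at the other primes. Ihara \cite{I86} showed that $\rho_\ell$ factors through it, and asked whether it acts faithfully. For odd regular $\ell$ this follows from work of Sharifi \cite{Sha} and Brown's theorem. That result does not cover $\ell=2$, and it does not give surjectivity.

\subsection{Main algebraic input: derivations in characteristic $\ell$}
The Deligne--Drinfeld bound controls the rank of each graded piece of $\GT_\ell$. To prove surjectivity it therefore suffices to find that many Galois elements whose leading terms stay independent modulo $\ell$. We produce two or three elements by Kummer theory, and show that their leading terms generate a \emph{free} Lie algebra of derivations of $\ff_\ell\langle x,y\rangle$. One of these elements has nontrivial cyclotomic character, and commutators with it supply generators in all higher odd weights.

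The idea of building higher generators by such commutators is Sharifi's \cite{Sha}. For $\ell=2$, the freeness of the Lie algebra that arises is due to Willwacher \cite[\S4]{W}, following \cite{O}. Our arguments for $\ell=3,5$ borrow from them the quotient by $x^\ell$. They borrow from Deligne \cite{De} the idea of reducing a depth-graded Ihara bracket modulo $\ell$ and killing one letter.

\subsection{Statement of main results}

\subsubsection{The little disks operad}
Write $\Aut_\ell(LD)$ for the space of homotopy automorphisms of $C^*(LD,\bar\ff_\ell)$, viewed as an operad in the opposite of the $\infty$-category of $E_\infty$-algebras over $\bar\ff_\ell$. This is the structure preserved by the actions of \cite{V}. By Mandell's theorem it encodes the $\ell$-completion of $LD$.

\begin{thm}\label{thm:ld}
Let $\ell\in\{2,3,5\}$. The Galois action on the little disks operad induces an isomorphism
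$$\Gal(\Omega_\ell/\qq)\;\cong\;\pi_0\Aut_\ell(LD).$$
\end{thm}

\begin{cor}\label{cor:log}
Let $\ell\in\{2,3,5\}$. The $\bar\ff_\ell$-points of the log motivic Galois group map onto $\pi_0\Aut_\ell(LD)$, and up to homotopy they act through the mixed Tate quotient of $\Gamma_\qq$. Every element of $\pi_0\Aut_\ell(LD)$ extends to the cochains on the framed little disks operad and on the bordism operad $\mathrm{Bord}^{2,1}$.
\end{cor}

So at these primes the action of \cite{V} cannot be enlarged. No conjecture on log motives is used.

\subsubsection{The Grothendieck--Teichm\"uller group}
\begin{thm}\label{thm:gt}
Let $\ell\in\{2,3,5\}$. Then $\rho_\ell$ is surjective and induces an isomorphism $\Gal(\Omega_\ell/\qq)\cong\GT_\ell$. In particular $\GT_2$ is the free pro-$2$ product of $\zz_2$ and $\zz/2$.
\end{thm}

The proof also shows that Ihara's two lattices coincide at these primes, and that they form a free Lie algebra over $\zz_\ell$ (Corollary \ref{cor:lie}).

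\subsubsection{Other primes}
One would like Theorem \ref{thm:gt} for every prime. We neither prove nor disprove it for any $\ell\geq7$. We do obtain the following, where $\GT_\ell^m$ is the weight filtration of Section \ref{sec:weight}.

\begin{thm}\label{thm:large}
For each $n$, the map $\Gamma_\qq\to\GT_\ell/\GT_\ell^{n+1}$ is surjective for all but finitely many primes $\ell$.
\end{thm}

\section{Notations and conventions}

\noindent{\bf Groups.} $F$ is the free pro-$\ell$ group on $X,Y$, and $F=F_1\supset F_2\supset\cdots$ is its closed lower central series. We put $q=4$ if $\ell=2$ and $q=\ell$ otherwise. We write $K=\qq(\mu_q)$, with absolute Galois group $\Gamma_K$.

\smallskip\noindent{\bf Weight and depth} of a polynomial in noncommuting variables $x,y$ are its total degree and its degree in $y$. We write $y_i=\ad_x^i(y)$. For a Lie polynomial $\psi$ of weight at least $2$, let $D_\psi$ be the derivation
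$$x\mapsto0,\qquad y\mapsto[y,\psi].$$
Over $\zz_\ell$ or $\ff_\ell$ the map $\psi\mapsto D_\psi$ is injective, since only polynomials in $y$ commute with $y$. The Ihara bracket is defined by $[D_\psi,D_\phi]=D_{\{\psi,\phi\}}$.

\smallskip\noindent{\bf Free families.} A family of elements of a Lie algebra is \emph{free} if no nonzero Lie polynomial vanishes on it. We write $d_n$ for the dimension in weight $n$ of a free Lie algebra with one generator in each odd weight $3,5,7,\dots$. It does not depend on the field.

\smallskip\noindent{\bf Operads} are taken without operations of arity zero.

\section{The Grothendieck--Teichm\"uller group: basics}

\subsection{Definitions}
Following \cite[\S4]{Dr}, $\GT_\ell$ consists of the pairs $(\lambda,f)\in\zz_\ell^\times\times F_2$ such that
\begin{gather}
f(X,Y)f(Y,X)=1,\label{eq:I}\\
f(Z,X)Z^\nu f(Y,Z)Y^\nu f(X,Y)X^\nu=1,\label{eq:II}\\
\begin{split}
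&f(x_{12},x_{23}x_{24})f(x_{13}x_{23},x_{34})\\
&\qquad=f(x_{23},x_{34})f(x_{12}x_{13},x_{24}x_{34})f(x_{12},x_{23}).
\end{split}\label{eq:III}
\end{gather}
Here $XYZ=1$ and $\lambda=1+2\nu$, and \eqref{eq:III} holds in the pro-$\ell$ pure braid group on four strands. We regard $\GT_\ell$ as a closed subgroup of $\Aut(F)$ through
$$X\mapsto X^\lambda,\qquad Y\mapsto f^{-1}Y^\lambda f.$$
It injects into $\Out(F)$. Indeed, if this automorphism is conjugation by $h$, then $\lambda=1$, $h\in X^{\zz_\ell}$ and $fh\in Y^{\zz_\ell}$. Abelianizing gives $h=f=1$.

The group $F$ is the geometric pro-$\ell$ fundamental group of $\pp^1\setminus\{0,1,\infty\}$ at the tangential base point $\overrightarrow{01}$. An element $\sigma\in\Gamma_\qq$ acts on it by $\rho_\ell(\sigma)=(\chi(\sigma),f_\sigma)\in\GT_\ell$, where $\chi$ is the cyclotomic character \cite{I94}. The homomorphism $\rho_\ell$ is unramified at all primes other than $\ell$ \cite{I86}.

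\subsection{The weight filtration}\label{sec:weight}
For $m\geq1$ let $\GT_\ell^m$ be the set of pairs with $\lambda=1$ and $f\in F_m$. It is the kernel of the action on $F/F_{m+1}$, hence a normal subgroup. Note that $\GT_\ell^1=\GT_\ell^2$. Taking the class of $f$ in $F_m/F_{m+1}$ gives a continuous homomorphism
$$\psi_m:\GT_\ell^m\to\Lie_{\zz_\ell}(x,y)_m$$
with kernel $\GT_\ell^{m+1}$. We have $[\GT_\ell^m,\GT_\ell^n]\subset\GT_\ell^{m+n}$, and the maps $\psi_m$ turn commutators into Ihara brackets.

The linearizations of \eqref{eq:I}--\eqref{eq:III} at $\lambda=1$ define Drinfeld's graded Lie algebra $\grt$ over $\qq$. Therefore $\psi_m$ takes values in
$$\g_m:=(\grt_m\otimes\qq_\ell)\cap\Lie_{\zz_\ell}(x,y).$$
By \cite[Proposition 5.7]{Dr}, elements of $\grt$ also satisfy
\begin{equation}\label{eq:cable}
[y,\psi(x,y)]+[z,\psi(x,z)]=0,\qquad z=-x-y.
\end{equation}
We rely on the following theorem. Its proof in \cite{O,W} is at present available in preprint form.

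\begin{thm}[{\cite{O}, \cite[Theorem 1.1]{W}}]\label{thm:dd}
For all $n$ we have $\dim_\qq\grt_n\leq d_n$. Consequently, by \cite{B}, the Lie algebra $\grt$ is freely generated by elements $\sigma_m$ of odd weights $m\geq3$, in which $x^{m-1}y$ has coefficient $1$.
\end{thm}

In particular $\g_2=\g_4=0$.

\begin{lm}\label{lm:low}
Every element of $\g_3$ has the form $c(y_2+[y_0,y_1])$. Every element of $\g_5$ has the form
$$c\big(y_4+2[y_0,y_3]+\tfrac12[y_1,y_2]\big)+(\text{terms of depth}\geq3).$$
\end{lm}
\begin{proof}
Put $a=\ad_x$ and $b=\ad_y$. By \eqref{eq:I} we have $\psi(y,x)=-\psi(x,y)$. In weight $3$ this gives $\psi=c(a+b)y_1$. In weight $5$ it gives
$$\psi=\big(c(a^3+b^3)+\alpha(ba^2+ab^2)\big)y_1+\beta[y_1,(a-b)y_1],$$
whose part of depth at most $2$ is $cy_4+\alpha[y_0,y_3]+\beta[y_1,y_2]$.

To obtain $\psi(x,z)$, replace $y_1$ by $-y_1$ and $b$ by $-a-b$. We have $ba^2y_1=[y_0,y_3]$ and $a^2by_1=abay_1=[y_0,y_3]+[y_1,y_2]$. So $\psi(x,z)$ has no term of depth $1$, and its part of depth $2$ is
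$$(3c-\alpha)[y_0,y_3]+2(c-\alpha+\beta)[y_1,y_2].$$
By \eqref{eq:cable}, applying $a$ to this gives $c[y_0,y_4]$. Now
\begin{equation}\label{eq:theta}
a\big([y_0,y_3]-[y_1,y_2]\big)=[y_0,y_4],
\end{equation}
and $a$ is injective in positive depth. Hence $3c-\alpha=c$ and $2(c-\alpha+\beta)=-c$, that is, $\alpha=2c$ and $\beta=c/2$.
\end{proof}

\subsection{The level filtration}
Identify $\ff_\ell[[F]]$ with $\ff_\ell\langle\!\langle x,y\rangle\!\rangle$ by $X=1+x$, $Y=1+y$, and let $\m$ be the augmentation ideal. For $n\geq1$, say that $g\in\Aut(F)$ has \emph{level at least $n$} if $(g-1)\m^k\subset\m^{k+n}$ for all $k$. It is enough to check that $g(x)-x$ and $g(y)-y$ lie in $\m^{n+1}$.

In that case $g-1$ induces a derivation $\partial_ng$ of weight $n$ of the graded algebra $A=\ff_\ell\langle x,y\rangle$. The map $\partial_n$ is a homomorphism, and its kernel consists of the elements of level at least $n+1$. If $g,h$ have levels at least $m,n$, then $[g,h]=ghg^{-1}h^{-1}$ has level at least $m+n$, and
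$$\partial_{m+n}[g,h]=[\partial_mg,\partial_nh].$$
Also $g^\ell$ has level at least $\ell m$, because $g^\ell-1=(g-1)^\ell$.

An element $g\in\GT_\ell^m$ has level at least $m$, and
\begin{equation}\label{eq:compare}
\partial_mg=D_{\psi_m(g)}\bmod\ell .
\end{equation}
Elements with $\lambda\neq1$ can also have positive level. This is what makes the second filtration useful.

\begin{lm}\label{lm:lie}
Suppose that $f\in F_2$ lies in $1+\m^j$, where $2\leq j<2\ell$. Then the part of $f$ of weight $j$ is a Lie polynomial.
\end{lm}
\begin{proof}
This is clear if $f\in F_j$. If $f\in F_i$ with $2\le i<j$, its class in $F_i/F_{i+1}$ is divisible by $\ell$. We can then move $f$ into $F_{i+1}$ by multiplying by the $\ell$-th power of an element of $F_i$. Such a power lies in $1+\m^{2\ell}$, so the part of weight $j$ is unchanged.
\end{proof}

\section{Galois elements of low level}

\subsection{Kummer characters}\label{sec:kummer}
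Let $N\subset F$ be the kernel of the map to $\zz/q$ with $X\mapsto1$ and $Y\mapsto0$. It is free on $X^q$ and the elements $X^aYX^{-a}$, $0\leq a<q$. Let $\kappa_a:N\to\ff_\ell$ be the character dual to $X^aYX^{-a}$ in this basis, and put
$$\kappa(f)=\sum_a\kappa_a(f)(1+x)^a\in\ff_\ell[x]/(x^q).$$
For $k<q$, \emph{the coefficient of $x^k$ in $\kappa(f)$ equals the coefficient of $x^ky$ in $f$.} Indeed both sides are homomorphisms $N\to\ff_\ell$, and they agree on the generators. For $f\in F_2$ we have $\sum_a\kappa_a(f)=0$.

The next computation is a standard one of Ihara \cite{I91}.

\begin{lm}\label{lm:kummer}
There are a primitive $q$-th root of unity $\zeta$ and an identification $\mu_\ell\cong\ff_\ell$ with the following property. For $a\neq0$, the map $\sigma\mapsto\kappa_a(f_\sigma)$ on $\Gamma_K$ is the Kummer character of $1-\zeta^a\in K^\times/K^{\times\ell}$.
\end{lm}
\begin{proof}
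The group $N$ belongs to the cover with coordinate $u=t^{1/q}$. Choose $\zeta$ so that $X^aYX^{-a}$ encircles $u=\zeta^{-a}$. Then $\kappa_a$ is the monodromy of the function $w=(1-\zeta^au)^{1/\ell}$.

On Puiseux series at $t=0$, the loop $f_\sigma$ acts as $p^{-1}\sigma p\sigma^{-1}$. Here $p$ is continuation along $(0,1)$ and $\sigma$ acts on coefficients. At $t=0$ the series $w$ has coefficients in $K$. At $t=1$ it is $(1-\zeta^a)^{1/\ell}$ times a series with coefficients in $K$. So $f_\sigma$ multiplies $w$ by the same root of unity by which $\sigma$ multiplies $(1-\zeta^a)^{1/\ell}$.
\end{proof}

Let $V\subset K^\times/K^{\times\ell}$ be the span of the elements $1-\zeta^a$. It contains $\zeta$, since
\begin{equation}\label{eq:units}
1-\zeta^a=-\zeta^a(1-\zeta^{-a})
\end{equation}
and $-1\in K^{\times\ell}$. By Kummer theory, every linear form $k:V\to\ff_\ell$ is realized by some $\sigma\in\Gamma_K$. If $k(\zeta)\neq0$, then $\chi(\sigma)$ generates $1+q\zz_\ell$ topologically. If $k(\zeta)=0$, we can choose $\sigma$ with $\chi(\sigma)=1$, because $K(V^{1/\ell})\cap K(\mu_{\ell^\infty})=K(\zeta^{1/\ell})$.

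\subsection{The generators}
From here until the end of Section \ref{sec:image} we assume $\ell\in\{2,3,5\}$. Put $e=2$ for $\ell=2,3$, and $e=4$ for $\ell=5$.

\begin{prop}\label{prop:gens}
The group $\rho_\ell(\Gamma_K)$ contains the following elements.
\begin{enumerate}
\item For each odd $m$ with $3\leq m\leq e+1$, an element $s_m\in\GT_\ell^m$ such that the coefficient of $x^{m-1}y$ in $\psi_m(s_m)$ is a unit.
\item An element $\gamma=(\lambda,f)$ of level at least $e$, where $\lambda$ generates $1+q\zz_\ell$, such that $\delta=\partial_e\gamma$ is given by
$$\delta(x)=\epsilon x^\ell,\qquad\delta(y)=\epsilon y^\ell+[y,\phi].$$
Here $\epsilon\in\ff_\ell$, with $\epsilon=0$ if $\ell=2$, and $\phi$ is a Lie polynomial of weight $e$ whose part of depth one is a nonzero multiple of $y_{e-1}$.
\end{enumerate}
\end{prop}
\begin{proof}
We first find the possible orders of vanishing of $\kappa=\kappa(f_\sigma)$ at $x=0$.

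For $\ell=2$, the space $V$ has basis $1-i,1+i$. Thus $\kappa_1,\kappa_3$ are arbitrary, $\kappa_2=\kappa_1+\kappa_3=k(\zeta)$, and $\kappa_0=0$. We obtain $\kappa=X+X^2$, of order $1$, with $k(\zeta)\neq0$. We also obtain $\kappa=X+X^3$, of order $2$, with $k(\zeta)=0$.

For $\ell=3$ a basis of $V$ is $\zeta,1-\zeta$. For $\ell=5$ a basis is $\zeta,1-\zeta,1-\zeta^2$, because $1+\zeta$ is a root of unity times a fundamental unit. By \eqref{eq:units}, in both cases $a\mapsto\kappa_a$ can be any function on $\ff_\ell$ which has sum zero and linear odd part, and $k(\zeta)=\kappa_1-\kappa_{-1}$. In particular we can take $\kappa_a=a^j$ for $0\leq j\leq(\ell-1)/2$, with $a^0=1$. The coefficient of $x^i$ in $\kappa$ is then $\sum_aa^j\binom ai$, so $\kappa$ has order $\ell-1-j$. We have $k(\zeta)\neq0$ exactly when $j=1$.

In all three cases, therefore, there is an element $\gamma$ for which $\lambda$ generates $1+q\zz_\ell$ and $\kappa$ has order $e-1$. There is also an element $s_3$ for which $\lambda=1$ and $\kappa$ has order $2$. If $\ell=5$, there is a further element $t$ for which $\lambda=1$ and $\kappa$ has order $4$.

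Since $\g_2=0$, the element $s_3$ lies in $\GT_\ell^3$, and it satisfies (1). If $\ell=5$, Lemma \ref{lm:low} gives $\psi_3(t)=c\,\psi_3(s_3)$ with $c\in5\zz_5$. Put $s_5=ts_3^{-c}$, which lies in $\GT_5^4=\GT_5^5$. By Lemma \ref{lm:kummer}, $\kappa$ is a homomorphism on $\rho_5(\Gamma_K)$. So $s_5$ has the same $\kappa$ as $t$, and it satisfies (1).

Now consider $\gamma=(\lambda,f)$. We claim that $f\in1+\m^e$. This is clear for $e=2$. For $\ell=5$, the part of $f$ of weight $2$ is a multiple of $y_1$, and it vanishes because the coefficient of $xy$ does. The part of weight $3$ is then a Lie polynomial by Lemma \ref{lm:lie}, and it is antisymmetric by \eqref{eq:I}. It is therefore a multiple of $y_2+[y_0,y_1]$, and it vanishes because the coefficient of $x^2y$ does. This proves the claim.

Let $\phi$ be the part of $f$ of weight $e$. It is a Lie polynomial by Lemma \ref{lm:lie}, and its coefficient of $x^{e-1}y$ is nonzero. Finally, if $\lambda=1+qv$, then $X^\lambda-1=x+vx^q+\cdots$, and likewise for $Y$. Since $q=e+1$ for $\ell=3,5$ and $q>e+1$ for $\ell=2$, we obtain (2).
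\end{proof}

We write $\Delta_m=\partial_ms_m$ for these elements $s_m$.

\section{Free Lie algebras of derivations}

\begin{thm}\label{thm:free}
For $\ell=2,3$, the derivations $\delta,\Delta_3$ of $A$ form a free family. For $\ell=5$, the derivations $\delta,\Delta_3,\Delta_5$ form a free family.
\end{thm}

\subsection{Reductions}
We use three elementary criteria.
\begin{enumerate}
\item[(a)] A family is free if its image under some Lie homomorphism is free.
\item[(b)] In a $\zz$-graded Lie algebra, let $u_i=v_i+(\text{terms of higher degree})$ with each $v_i$ homogeneous. If the $v_i$ are free, so are the $u_i$. Indeed, the lowest homogeneous part of a relation among the $u_i$ is a relation among the $v_i$.
\item[(c)] A family $t,u_1,\dots,u_r$ is free if and only if the elements $\ad_t^ku_i$, $k\geq0$, are free and $t$ is not in the subalgebra they generate. This is Lazard elimination \cite[Chapter 0]{R}.
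\end{enumerate}

Let $B\subset A/(x^\ell)$ be the subalgebra generated by $y_0,\dots,y_{\ell-1}$. Write $u'=[x,u]$, so that $y_i'=y_{i+1}$ and $y_\ell=[x^\ell,y]=0$. The algebra $B$ is free on these $\ell$ generators. To see this, let $x$ act on the free algebra on the symbols $y_0,\dots,y_{\ell-1}$ by the derivation just written, and let $y$ act by left multiplication by $y_0$. Then $x^\ell$ acts by zero, and $\ad_x^iy$ acts by left multiplication by $y_i$.

The derivations $\delta$ and $D_\psi$ preserve the ideal $(x^\ell)$ and kill $x$ in the quotient. Hence they induce derivations of $B$ which commute with $u\mapsto u'$. Explicitly,
\begin{equation}\label{eq:leibniz}
D_\psi(y_n)=\sum_{i=0}^n\binom ni\,[y_i,\psi^{(n-i)}].
\end{equation}
In particular $D_\psi=-\ad\psi$ on $B$ whenever $\psi'=0$. These derivations preserve the ideal $(y_0)$ of $B$, so they also act on
$$\bar B=B/(y_0)=\ff_\ell\langle y_1,\dots,y_{\ell-1}\rangle .$$
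By (a), it is enough to prove freeness on $B$ or on $\bar B$. We rescale $\delta$ and the $\Delta_m$ freely.

\subsection{The prime $2$}
This is the argument of \cite[\S4.2]{W}. Here $y_2=0$ in $B$, so $\delta=D_{y_1}$ and $\Delta_3=D_{[y_0,y_1]}$. We have $y_1'=0$ and $[y_0,y_1]'=0$. Thus our derivations are $\ad y_1$ and $\ad[y_0,y_1]$. The elements $y_1,[y_0,y_1]$ are free by (c), and $\ad$ is injective on $\Lie(y_0,y_1)$.

\subsection{The prime $3$}
Grade derivations of $\bar B$ by depth. The term $\epsilon y^3$ in $\delta$ raises depth by $2$. So the components of $\delta$ and $\Delta_3$ of depth $1$ are $D_{y_1}$ and $D_{y_2}$, and there are no lower ones. Since $y_2'=0$, we have $D_{y_2}=-\ad y_2$. On $\bar B$, formula \eqref{eq:leibniz} gives
$$D_{y_1}(y_1)=0,\qquad D_{y_1}(y_2)=2[y_1,y_2]+[y_2,y_1]=[y_1,y_2].$$
So $D_{y_1}=\ad y_1$. The derivations $\ad y_1,\ad y_2$ of $\ff_3\langle y_1,y_2\rangle$ are free, and (b) applies.

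\subsection{The prime $5$}
In this case the components of $\Delta_3$ and $\Delta_5$ of depth $1$ commute on $B$, so we need the next term of $\Delta_5$. We work in the Lie algebra of derivations of $\bar B=\ff_5\langle y_1,y_2,y_3,y_4\rangle$ \emph{modulo inner derivations}, graded by depth.

The derivation $D_{y_4}$ is inner. Since $\frac12=-2$ in $\ff_5$, Lemma \ref{lm:low} shows that, up to nonzero scalars and terms of higher depth,
$$\Delta_3=D_{y_2},\qquad\delta=D_{y_3},\qquad\Delta_5=D_\theta,\quad\text{where }\theta=[y_0,y_3]-[y_1,y_2].$$
By \eqref{eq:theta}, in $B$ we have $\theta'=[y_0,y_4]$, $\theta''=[y_1,y_4]$ and $\theta'''=[y_2,y_4]$.

Represent the class of $D_\psi$ by $E_\psi=D_\psi+\ad\psi$. On $\bar B$ it is given by \eqref{eq:leibniz} with the terms $i=0$ and $i=n$ removed. The derivatives of $\psi$ are taken in $B$, before setting $y_0=0$. Thus each $E_\psi$ kills $y_1$, and its other values are as follows.
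$$
\begin{array}{c|ccc}
\psi&E_\psi(y_2)&E_\psi(y_3)&E_\psi(y_4)\\ \hline
y_2&2[y_1,y_3]&3[y_1,y_4]+3[y_2,y_3]&[y_2,y_4]\\
y_3&2[y_1,y_4]&3[y_2,y_4]&-[y_3,y_4]\\
\theta&0&3[y_1,[y_1,y_4]]&[[y_2,y_1],y_4]
\end{array}
$$
The last entry is $4[y_1,[y_2,y_4]]+6[y_2,[y_1,y_4]]$, reduced modulo $5$.

Now use a second grading, in which $y_1,y_4$ have degree $1$ and $y_2,y_3$ have degree $0$. For $u\in\Lie(y_1,y_2,y_3)$, let $T_u$ be the derivation which kills $y_1,y_2,y_3$ and sends $y_4$ to $[u,y_4]$. Let $S$ be the derivation
$$y_1\mapsto0,\qquad y_2\mapsto0,\qquad y_3\mapsto3[y_2,y_3],\qquad y_4\mapsto[y_2,y_4].$$
The lowest components of the three rows of the table are $S$, $-T_{y_3}$ and $T_{[y_2,y_1]}$. They all kill $y_1$ and $y_2$, and no nonzero inner derivation does so. By (b), applied to each of the two gradings, it remains to prove that these three derivations are free.

The map $u\mapsto T_u$ is injective. Evaluating on the generators gives
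$$[T_u,T_v]=-T_{[u,v]},\qquad[S,T_u]=T_{d(u)},\quad\text{where }d=S-\ad y_2.$$
We have $d(y_2)=0$, $d(y_3)=2[y_2,y_3]$ and $d(y_1)=-[y_2,y_1]$. Hence
$$d^k(y_3)=2^k\ad_{y_2}^ky_3,\qquad d^k[y_2,y_1]=(-1)^k\ad_{y_2}^{k+1}y_1 .$$
For $k\geq0$ these elements form a free family, by (c) applied to $y_2,y_3,y_1$. Also $S$ is not of the form $T_u$, because it moves $y_3$. A second application of (c) completes the proof of Theorem \ref{thm:free}.\qed

\section{The image and the kernel of the Galois action}\label{sec:image}

Let $H\subset\rho_\ell(\Gamma_K)$ be the closed subgroup generated by the elements of Proposition \ref{prop:gens}. There are $r$ of them, where $r=2$ for $\ell=2,3$ and $r=3$ for $\ell=5$. Put $H^m=H\cap\GT_\ell^m$.

\subsection{Surjectivity}
For odd $m>e+1$ define recursively $\Delta_m=[\delta,\Delta_{m-e}]$. We now have one derivation $\Delta_m$ in each odd weight $m\geq3$. They form a free family, by Theorem \ref{thm:free} and criterion (c).

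\begin{prop}\label{prop:induction}
For every $n\geq2$ the following hold.
\begin{enumerate}
\item If $n$ is odd, there is an element $s_n\in H^n$ with $\partial_ns_n=\Delta_n$.
\item $\psi_n(H^n)=\g_n$.
\end{enumerate}
\end{prop}
\begin{proof}
Assume both statements in all weights below $n$.

(1) We may assume $n>e+1$. Put $m=n-e\geq3$ and $\tau=[\gamma,s_m]$. Then $\tau$ has level at least $n$, and $\partial_n\tau=\Delta_n$. Also $\tau\in H^m$, because $\GT_\ell^m$ is normal. We move $\tau$ into $H^n$ one step at a time.

Suppose $\tau\in H^j$ with $m\leq j<n$. Since $\partial_j\tau=0$, formula \eqref{eq:compare} shows that $\psi_j(\tau)$ is divisible by $\ell$ in $\Lie_{\zz_\ell}(x,y)$. By the definition of $\g_j$, it is then divisible by $\ell$ in $\g_j$. By (2) in weight $j$ there is an $\eta\in H^j$ with $\psi_j(\tau)=\ell\,\psi_j(\eta)$. Thus $\tau\eta^{-\ell}\in H^{j+1}$. The element $\eta^\ell$ has level at least $\ell m$, and $\ell m>m+e=n$. So replacing $\tau$ by $\tau\eta^{-\ell}$ keeps the level at least $n$ and does not change $\partial_n\tau$. After $e$ steps we obtain $s_n$.

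(2) Consider the iterated commutators of total weight $n$ in the elements $s_m$, $m\leq n$. They lie in $H^n$. Their images under $\partial_n$ are the corresponding Lie monomials in the $\Delta_m$, which span a space of dimension $d_n$. By \eqref{eq:compare}, the image of $H^n$ in $\g_n/\ell\g_n$ has dimension at least $d_n$. By Theorem \ref{thm:dd} it is therefore all of $\g_n/\ell\g_n$. Since $\psi_n(H^n)$ is a $\zz_\ell$-submodule, Nakayama's lemma gives (2).
\end{proof}

\begin{cor}\label{cor:lie}
For $\ell\in\{2,3,5\}$, the graded Lie algebra of the Galois image is $\bigoplus_n\g_n$. It is a free Lie algebra over $\zz_\ell$ with one generator in each odd weight $\geq3$.
\end{cor}
\begin{proof}
The preceding proof shows that the elements $\psi_m(s_m)$ generate, and that $\g_n$ has rank $d_n$.
\end{proof}

Proposition \ref{prop:induction} gives $\GT_\ell^n=H^n\GT_\ell^{n+1}$ for all $n$. As $H$ is closed, it contains $\GT_\ell^1$. As it contains $\gamma$, we get
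\begin{equation}\label{eq:H}
H=\rho_\ell(\Gamma_K)=\{(\lambda,f)\in\GT_\ell:\lambda\equiv1\bmod q\}.
\end{equation}
The cyclotomic character is surjective, so $\rho_\ell$ is surjective.

\subsection{Injectivity}
By \eqref{eq:H} and the weight filtration, $H$ is a pro-$\ell$ group.

\begin{lm}\label{lm:Hfree}
The pro-$\ell$ group $H$ is free on its $r$ given generators.
\end{lm}
\begin{proof}
Call the generators $g_1,\dots,g_r$, starting with $\gamma$. Let $n_i$ be the corresponding levels $e$, $3$ and, if $\ell=5$, $5$. Let $\Phi$ be the free pro-$\ell$ group of rank $r$, and write $\ff_\ell[[\Phi]]=\ff_\ell\langle\!\langle t_1,\dots,t_r\rangle\!\rangle$ with $t_i$ of degree $n_i$. This algebra acts on $\ff_\ell[[F]]$ by $t_i\mapsto g_i-1$.

Take $w\neq1$ in $\Phi$, and let $P\neq0$ be the part of $w-1$ of lowest degree, say $n$. Then $w$ acts with level at least $n$, and $\partial_nw=P(\partial_{n_1}g_1,\dots,\partial_{n_r}g_r)$. Since $w$ is grouplike, $P$ is primitive for the coproduct making the $t_i$ primitive. So $P$ lies in the free restricted Lie algebra, and each $[P,t_i]$ is an ordinary Lie polynomial.

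If $w$ acted trivially, these Lie polynomials would vanish on the derivations $\partial_{n_i}g_i$. They would then be zero, by Theorem \ref{thm:free}. So $P$ would be central, which is impossible because $r\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gt}]
We have proved surjectivity. The field $\Omega_\ell$ is also the maximal pro-$\ell$ extension of $K$ unramified outside $\ell$. Since $H$ is pro-$\ell$, the map $\rho_\ell$ factors through $\Gal(\Omega_\ell/\qq)$. The kernel of the induced map has trivial cyclotomic character, so it lies in $\Gal(\Omega_\ell/K)$.

The field $K$ has class number one. By Kummer theory, $\Gal(\Omega_\ell/K)$ is therefore generated by
$$\dim_{\ff_\ell}\big(\mathcal O_K[1/\ell]^\times\otimes\ff_\ell\big)=r$$
elements. We thus have surjections $\Phi\to\Gal(\Omega_\ell/K)\to H\cong\Phi$. A surjective endomorphism of a finitely generated profinite group is bijective. So both maps are isomorphisms, and the kernel is trivial.

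For $\ell=2$, the Frattini quotient of $\Gal(\Omega_2/\qq)$ is $\Gal(\qq(\mu_8)/\qq)$. Hence $\gamma$ and complex conjugation generate $\GT_2$, and we get a surjection from the free pro-$2$ product of $\zz_2$ and $\zz/2$. The preimage of $H$ has index $2$ and is generated by two elements. It maps isomorphically onto $H$ by the argument just given.
\end{proof}

\section{Applications}

\subsection{Automorphisms of little disks}
\begin{proof}[Proof of Theorem \ref{thm:ld} and Corollary \ref{cor:log}]
By Proposition \ref{prop:aut} below, the action in arity $3$ identifies $\pi_0\Aut_\ell(LD)$ with $\GT_\ell\subset\Out(F)$. In arity $3$, the Galois action of \cite[Appendix B]{V} is the natural action on the \'etale cochains of $\mathrm{Conf}_3$. The map
$$\mathrm{Conf}_3\to\pp^1\setminus\{0,1,\infty\},\qquad(z_1,z_2,z_3)\mapsto\frac{z_2-z_1}{z_3-z_1},$$
is defined over $\qq$, and on fundamental groups it is the quotient by the center. So $\sigma\in\Gamma_\qq$ goes to the outer class of $\rho_\ell(\sigma)$. Theorem \ref{thm:ld} now follows from Theorem \ref{thm:gt}.

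The Galois action factors through the log motivic Galois group, which gives the first part of the corollary. The second part holds because in \cite{V} the maps from $LD$ to the framed and bordism operads are Galois equivariant on cochains.
\end{proof}

The same proof applies to any Galois action on $C^*(LD,\bar\ff_\ell)$ which is the natural one in arity $3$.

\subsection{Large primes}
We use two arithmetic results. Let $\omega$ be the Teichm\"uller character and let $m\geq3$ be odd. Soul\'e \cite{So} proved that the $\omega^{1-m}$-eigenspace of the $\ell$-part of the class group of $\qq(\mu_\ell)$ vanishes when $\ell$ is large in terms of $m$. By Mazur and Wiles \cite{MW}, it has the same order as the corresponding eigenspace of the units modulo the cyclotomic units. Together these show that, for large $\ell$, the element
$$\eta_m=\prod_{a=1}^{\ell-1}(1-\zeta^a)^{a^{m-1}}$$
is nonzero in the $\omega^{1-m}$-eigenspace of $K^\times/K^{\times\ell}$.

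\begin{proof}[Proof of Theorem \ref{thm:large}]
Below, $m$ ranges over the odd integers with $3\leq m\leq n$. Take $\ell>n+1$ so large that all the $\eta_m$ are nonzero. By Theorem \ref{thm:dd} we may also assume that the $\sigma_m$ are $\ell$-integral and that their Lie monomials span $\g_j$ over $\zz_\ell$ for $j\leq n$. Ihara brackets have no terms of depth one. So this spanning property persists if each $\sigma_m$ is replaced by any element of $\g_m$ in which $x^{m-1}y$ has unit coefficient.

Put $G^j=\rho_\ell(\Gamma_\qq)\cap\GT_\ell^j$. By Lemma \ref{lm:kummer}, the map
$$k_m=\sum_aa^{m-1}\kappa_a:G^1\to\ff_\ell$$
is the Kummer character of $\eta_m$. On $G^m$ the sums $\sum_a\binom ai\kappa_a$ vanish for $i<m-1$. Hence on $G^m$ the character $k_m$ is $(m-1)!$ times the coefficient of $x^{m-1}y$ in $\psi_m$, modulo $\ell$.

The elements $\zeta$ and $\eta_m$ lie in distinct eigenspaces. By Section \ref{sec:kummer}, there are elements $g_m\in G^1$ with $k_m(g_m)\neq0$ and $k_{m'}(g_m)=0$ for $m'\neq m$.

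We construct inductively $s_m\in G^m$ with $k_m(s_m)\neq0$ and $k_{m'}(s_m)=0$ for $m'>m$. The leading terms of $s_3,\dots,s_{m-2}$ generate $\g_j$ for all $j<m$. So the closed subgroup generated by these elements contains an $h$ with $g_mh\in G^m$. All the $k_{m'}$ with $m'\geq m$ vanish on $h$, and we take $s_m=g_mh$.

It follows that $\psi_j(G^j)=\g_j$ for all $j\leq n$. Since the cyclotomic character is surjective, the theorem follows.
\end{proof}

The method of Theorem \ref{thm:free} cannot reach all primes. Ihara \cite{I02} found a relation of weight $12$ among the odd generators modulo $691$, so freeness fails at that prime.

\appendix
\section{Homotopy automorphisms at one prime}

The following is the pro-$\ell$ version of the theorems of Fresse \cite{F} and Horel \cite{H}, which rest on Drinfeld's computation \cite[\S4]{Dr}. We recall their argument in this setting. Write $P_n$ for the pure braid group and $P_n^{(\ell)}$ for its pro-$\ell$ completion. The quotient of $P_3^{(\ell)}$ by its center is $F$, with $X=x_{12}$ and $Y=x_{23}$.

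\begin{prop}\label{prop:aut}
For every prime $\ell$, the action in arity $3$ gives an isomorphism from $\pi_0\Aut_\ell(LD)$ onto $\GT_\ell\subset\Out(F)$.
\end{prop}
\begin{proof}
The functor $C^*(-,\bar\ff_\ell)$, from spaces to the opposite of the $\infty$-category of $E_\infty$-algebras, has the right adjoint $M=\Map(-,\bar\ff_\ell)$. So the endomorphisms of $C^*(LD,\bar\ff_\ell)$ are the derived operad maps from $LD$ to $MC^*(LD,\bar\ff_\ell)$.

For a finite complex $T$, the space $MC^*(T,\bar\ff_\ell)$ is the limit of the $\ell$-profinite completion of $T$; see \cite{M} and \cite[\S3]{L}. The space $LD_n$ is a $K(P_n,1)$. The group $P_n$ is an iterated semidirect product of free groups acting trivially on each other's abelianizations, so it has the same mod $\ell$ cohomology as $P_n^{(\ell)}$. Hence $MC^*(LD_n,\bar\ff_\ell)$ is a $K(P_n^{(\ell)},1)$. Our target is thus the nerve of the $\ell$-completion $\mathrm{PaB}_\ell$ of the operad of parenthesized braids.

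The operad $\mathrm{PaB}$ is a cofibrant model for the operad of fundamental groupoids of $LD$ \cite{H}. Homotopy classes of endomorphisms are therefore isomorphism classes of maps $\mathrm{PaB}\to\mathrm{PaB}_\ell$. Such a map consists of a binary object, a braiding and an associator which satisfy the pentagon and hexagon identities \cite[Theorem I.6.2.4]{F}. Up to isomorphism the object is the standard one. The remaining data are then exactly the solutions $(\nu,f)\in\zz_\ell\times F_2$ of \eqref{eq:I}--\eqref{eq:III}, by \cite[\S4]{Dr}.

The map given by $(\nu,f)$ acts on $H^1(LD_n)$ by $\lambda=1+2\nu$. Since the cohomology is generated in degree one, the map is an equivalence exactly when $\lambda$ is a unit. It acts on $F$ by $X\mapsto X^\lambda$, $Y\mapsto f^{-1}Y^\lambda f$. So the image of $\pi_0\Aut_\ell(LD)$ in $\Out(F)$ is $\GT_\ell$. The homomorphism is injective, because the outer class determines $(\lambda,f)$.
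\end{proof}

\end{document}
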